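# Solutions of Nekrasov's equation for sheaves on affine varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the operator equation $\sum_i[Z_i^\dagger,Z_i]=m\hbar$, proposed by Nekrasov for noncommutative instantons and extended by Bhattacharya and Kontsevich to sheaves with $m$-dimensional support in $\mathbb C^n$. We prove the conjectured existence and uniqueness for all $2\le m\le n$ and all $\hbar>0$. The sheaf and its support may have arbitrary isolated singularities, and the support is assumed smooth and transverse at infinity. Conversely, a metric at infinity is the boundary value of a solution only if it satisfies a twisted Hermitian Yang–Mills equation, so solvability is equivalent to polystability at infinity. We also establish the conjectured classical limit when the support is smooth and the double dual of the sheaf is locally free. The solution is squeezed between upper and lower bounds generated by a Stieltjes continued fraction.

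## 1 Introduction

A finitely generated module $M$ over $\mathbb C[z_1,\dots,z_n]$ can be quantized by choosing a Hermitian inner product $h$ on it, so that the coordinates act on the completion as commuting unbounded operators $Z_i$. If the support of $M$ has dimension $m$, then *Nekrasov's equation* for $h$ is
$$\sum_{i=1}^n[Z_i^\dagger,Z_i]=m\hbar\,\mathbf 1. \tag{1.1}$$
The basic solution is the Fock inner product on the polynomial ring. For $m=0$ this is King's moment map equation [1]. For $m=1$ it describes static membranes, or quantum minimal surfaces [2, 3], and for $m=n$ it describes instantons on noncommutative $\mathbb R^{2n}$.

Bhattacharya and Kontsevich [4, §2.3.3] record two informal conjectures of Nekrasov, for torsion-free sheaves that are locally free off a finite set and trivial at infinity. The first says that (1.1) has a unique solution under an appropriate boundary condition. The second says that this solution approaches a Hermitian Yang–Mills (HYM) metric as $\hbar\to0$. They propose that the same should hold for pure sheaves of any dimension, with the trivialization replaced by an extension to the hyperplane at infinity carrying a HYM metric.

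The earlier results known to us concern special cases. For $m=n=2$, with trivial data at infinity, solutions come from the deformed ADHM construction [5, 6, 7]. For powers of the maximal ideal there are explicit rotationally symmetric solutions in every dimension [8]. For curves, Cornalba and Taylor [2] gave a formal expansion in $\hbar$ using Bergman projections. Existence and uniqueness of the positive solution for the parabola was established by Clarkson, Dzhamay, Hone and Mitchell [9]; see also [3, 10, 11]. We know of no general existence theorem for $1<m<n$, or for a non-trivial bundle at infinity.

We take our strategy from [9], where a fixed point map produces nested upper and lower bounds and a Stieltjes continued fraction forces them together. Here there is no reduction to a scalar recurrence, so the bounds are inner products and the continued fraction is used to define the map itself.

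To make the conjectures precise, let $\bar X\subset\mathbb P^n$ be a reduced variety of pure dimension $m\ge2$, which is smooth along the hyperplane at infinity and meets it transversally in $D$. Put $X=\bar X\setminus D$. Let $\mathcal E$ be a torsion-free coherent sheaf with support $\bar X$, locally free near $D$, and let $M=\Gamma(X,\mathcal E)$. Outside a finite set $\Sigma$, the sheaf is a vector bundle $E$ on the manifold $X^\circ=X\setminus\Sigma$. We write
$$r=|z|,\qquad y=1+r^2,\qquad \omega=i\partial\bar\partial r^2,\qquad \omega_{FS}=i\partial\bar\partial\log y .$$
Curvature is normalized by $F(e^{-\varphi})=i\partial\bar\partial\varphi$, and the trace $\Lambda$ by $\Lambda\omega=m$. We set $\Delta=\Lambda i\partial\bar\partial$ and $S=\Lambda\,\mathrm{Ric}$. The symbols $\Lambda_D,S_D$ refer to $(D,\omega_{FS})$.

A *metric at infinity* consists of a Hermitian metric $H_D$ on $\mathcal E|_D$ and a locally constant real function $\gamma$ on $D$. Choose a smooth metric $H$ on $E$ with two properties. Near $D$ it equals $y^\gamma\hat H$, where $\hat H$ extends $H_D$ smoothly. Near $\Sigma$ it is induced by the embedding $\mathcal E|_X\subset\mathcal O_X^{\,d}$ given by generators of the dual module. For a metric $W$ on $E$, put
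$$h_W(f)=\int_{X^\circ}|f|_W^2\,e^{-r^2/\hbar}\,dV .$$
Let $\mathcal H$ be the space of holomorphic sections of $\mathcal E$ over $X$ with $h_H(f)<\infty$, and let $Z_i$ be multiplication by $z_i$ on $\mathcal D=\{f\in\mathcal H: z_if\in\mathcal H\ \forall i\}$.

An inner product $h$ equivalent to $h_H$ is a *solution* if $\sum Z_i^\dagger Z_i=\sum Z_iZ_i^\dagger+m\hbar$ as closed quadratic forms, including equality of domains. It is *asymptotic to* $(H_D,\gamma)$ if $h-h_H$ is represented by a compact operator. By Lemma 3.2, this does not depend on the choice of $H$. (The condition $[Z_i^\dagger,Z_j]=\hbar\delta_{ij}+\text{trace class}$, tentatively suggested in [4] for $m=n$, contradicts (1.1) when $m<n$.)

**Theorem 1.1.** *Let $\hbar>0$. Equation (1.1) has a solution asymptotic to $(H_D,\gamma)$ if and only if*
$$\Lambda_DF(H_D)+\tfrac12S_D=(m-1)\left(\gamma+\tfrac m2\right). \tag{1.2}$$
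*This solution is unique, $\mathcal H$ is the completion of $M$ with respect to it, and $M$ is dense in $\mathcal D$ for the graph norm. A solution exists for some metric at infinity if and only if $\mathcal E|_D$ is slope polystable on each connected component of $D$.*

In particular, every rank one sheaf of this kind can be quantized, including the coordinate ring of $X$. Equation (1.2) is the HYM equation for $\mathcal E|_D\otimes K_D^{-1/2}$, so the metric proposed in [4] needs a conformal correction. An analogous correction occurs in the formal expansion of [2] and in Wang's theorem on balanced metrics [12]. The corresponding expression on $X^\circ$ is
$$\Phi(W)=\Lambda F(W)+\tfrac12S .$$

**Theorem 1.2.** *Assume (1.2), and suppose that $X$ is smooth and $M^{**}$ is locally free. Then $M^{**}$ has a unique metric $H_{\rm cl}$ with $\Phi(H_{\rm cl})=0$ and $H^{-1}H_{\rm cl}\to1$ at infinity. For small $\hbar$, the solution $h_\hbar$ of Theorem 1.1 satisfies*
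$$h_{H_{\rm cl}\exp(-C\varepsilon_\hbar)}\le h_\hbar\le h_{H_{\rm cl}\exp(C\varepsilon_\hbar)},\qquad \varepsilon_\hbar(z)=\hbar^{1/2}+\sum_{p\in\Sigma}\Big(1+\frac{|z-p|^2}{\hbar}\Big)^{-1/4},$$
*with $C$ independent of $\hbar$.*

This covers all the sheaves in Nekrasov's second conjecture. Indeed, in that case $S=0$, and $M^{**}$ is locally free for $n=2$ and free for $n\ge3$ by [13].

## 2 Upper and lower bounds: cold open

In this section $\mathcal H$ is any Hilbert space and $c>0$. The operators $Z_i$ have a common dense domain $\mathcal D$, and $f\mapsto(Z_1f,\dots,Z_nf)$ is closed and bounded below. All inner products are equivalent to the given one, and $h(f)$ means $h(f,f)$. Consider the closed forms
$$a_h(f)=\sum h(Z_if)\ \text{ on }\mathcal D,\qquad b_h(f)=\sum h(Z_i^\dagger f)\ \text{ on }\mathcal D_h=\bigcap\operatorname{dom}Z_i^\dagger,$$
where adjoints refer to $h$. Let $A,B$ be the associated operators, and put $Q_h=a_h-b_h-ch$.

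We call $h$ a *subsolution* if $\mathcal D\subset\mathcal D_h$ and $Q_h\ge0$ on $\mathcal D$, that is, if $A\ge B+c$. We call it a *supersolution* if $\mathcal D_h\subset\mathcal D$ and $Q_h\le0$ on $\mathcal D_h$. A solution is both.

Fix an inner product $h_0$ with $\mathcal D_{h_0}$ dense, and denote its adjoints by $*$. If $h=h_0(G\,\cdot,\cdot)$, then $Z_i^\dagger=G^{-1}Z_i^*G$, and the equation formally reads
$$\mathbf A_G=G\,\mathbf B_G\,G+cG,\qquad \mathbf A_G=\sum Z_i^*GZ_i,\qquad \mathbf B_G=\sum Z_iG^{-1}Z_i^* .$$
The form domains of $\mathbf A_G,\mathbf B_G$ are $\mathcal D,\mathcal D_{h_0}$, independently of $G$. For positive numbers, the equation $\mathbf A=\mathbf Bx^2+cx$ is solved by $x=\mathbf A\psi(\mathbf{AB})$, where
$$\psi(s)=\cfrac1{c+\cfrac s{c+\cfrac s{c+\cdots}}}=\frac2{c+\sqrt{c^2+4s}}=\int\frac{d\nu(\lambda)}{1+\lambda s}. \tag{2.1}$$
Here $\nu$ is the image of $(2\pi c)^{-1}\sqrt{(4-t)/t}\,dt$ on $(0,4)$ under $\lambda=t/c^2$. This suggests the map
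$$T(G)=\int J_\lambda(G)\,d\nu(\lambda),\qquad J_\lambda(G)=(\mathbf A_G^{-1}+\lambda\mathbf B_G)^{-1}, \tag{2.2}$$
where the integral is one of non-negative quadratic forms. It is an unbounded version of a Kubo–Ando mean [14], and its monotonicity reflects the comparison principle for matrix Riccati equations [15].

The induced map on inner products does not depend on $h_0$, because $A^{-1}=\mathbf A_G^{-1}G$ and $B=\mathbf B_GG$ give
$$T(h)(f)=\int h\big((A^{-1}+\lambda B)^{-1}f,f\big)\,d\nu(\lambda). \tag{2.3}$$

**Proposition 2.1.** *If $h_-\le h_+$ are a subsolution and a supersolution, then*
$$h_-\le Th_-\le T^2h_-\le\cdots\le T^2h_+\le Th_+\le h_+,$$
*and both sequences converge to solutions.*

*Proof.* Take $h_0=h_-$. By (2.1) and the spectral theorem,
$$\int\big((B+c)^{-1}+\lambda B\big)^{-1}d\nu=(B+c)\,\psi\big(B(B+c)\big)=1. \tag{2.4}$$
For $h_+$ we have $A^{-1}+\lambda B\ge(B+c)^{-1}+\lambda B$. Thus each $J_\lambda$ is bounded there, and $Th_+\le h_+$. Both $\mathbf A_G^{-1}$ and $\mathbf B_G$ reverse order in $G$, so $J_\lambda$ and $T$ are defined and order-preserving on $[h_-,h_+]$. In the same way (2.4) gives $Th_-\ge h_-$, and the chain of inequalities follows.

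Let $G_k\to G$ be either monotone sequence, so that $G_k^{\pm1}\to G^{\pm1}$ strongly. On the Hilbert space $\mathcal D$, the forms of $\mathbf A_{G_k}$ are represented by uniformly bounded, uniformly positive, strongly convergent operators. Their inverses therefore converge strongly, and so $\mathbf A_{G_k}^{-1}\to\mathbf A_G^{-1}$. The same argument on $\mathcal D_{h_0}$ gives $J_\lambda(G_k)\to J_\lambda(G)$. Dominated convergence yields $T(G)=G$.

Now work with the limiting inner product $h$. The form $x\mapsto b_h(A^{1/2}x)$ has the dense domain $A^{-1/2}\mathcal D_h$. It is closed, because $A^{-1}+B$ has a positive lower bound. Let $Y$ be its operator. The variational formula for an inverse, with $\xi=A^{1/2}x$, gives
$$h\big((1+\lambda Y)^{-1}g,g\big)=\sup_{\xi\in\mathcal D_h}\Big\{2\operatorname{Re}h(A^{-1/2}g,\xi)-h(A^{-1}\xi,\xi)-\lambda b_h(\xi)\Big\}.$$
Hence $(1+\lambda Y)^{-1}=A^{-1/2}(A^{-1}+\lambda B)^{-1}A^{-1/2}$. Integrating and using $Th=h$, we find $\psi(Y)=A^{-1}$, so $Y=A^2-cA$. The form domain of $Y$ is thus $\operatorname{dom}A$. It follows that $\mathcal D_h=A^{1/2}\operatorname{dom}A=\mathcal D$ and $b_h=a_h-ch$. ∎

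To bring the two limits together we need a maximum principle.

**Lemma 2.2.** *Suppose that $k\le h$, that $\mathcal D_h\subset\mathcal D\subset\mathcal D_k$, and that $Q_h-Q_k\le q$ on $\mathcal D_h$ for a bounded form $q$. Then $q\ge0$ on the subspace $V=\{f:h(f)=k(f)\}$. If $q=0$ and $\dim V<\infty$, then $V\subset\mathcal D$ and $Z_iV\subset V$ for all $i$.*

*Proof.* Write $k=h(G\,\cdot,\cdot)$ with $G\le1$, put $\delta=h-k$, and let $B$ refer to $h$. For $f\in\operatorname{dom}B$ we have $Gf\in\mathcal D_h$, and
$$b_k(f)\ge b_h(Gf)\ge2\operatorname{Re}b_h(Gf,f)-b_h(f)=b_h(f)-2\operatorname{Re}\delta(f,Bf).$$
Consequently
$$\sum\delta(Z_if)\le q(f)+2\operatorname{Re}\delta\big(f,(B+\tfrac c2)f\big).$$
Take $f\in V$ and apply this to $f_t=e^{-t(B+c/2)}f$ for $t>0$. The last term is $-\frac d{dt}\delta(f_t)$. Since $\delta(f_0)=0$ and $\delta\ge0$,
$$0\le\int_0^t\sum\delta(Z_if_s)\,ds\le\int_0^tq(f_s)\,ds .$$
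Dividing by $t$ and letting $t\to0$ gives $q(f)\ge0$.

If $q=0$, then for almost all $s>0$ the vector $f_s$ lies in $V'=\{g\in\mathcal D:Z_ig\in V\ \forall i\}$. If $V$ is finite-dimensional then so is $V'$. It is then closed, so $f\in V'$. ∎

**Corollary 2.3.** *Suppose the $Z_i$ have no non-zero finite-dimensional invariant subspace. Then two solutions whose difference is compact are equal.*

*Proof.* Let $h,k$ be the solutions. If $\lambda=\sup k/h>1$, then $\lambda$ is an eigenvalue of finite multiplicity, and Lemma 2.2 applied to $k\le\lambda h$ gives a contradiction. So $k\le h$, and by symmetry $k=h$. ∎

It remains to find the starting bounds $h_\pm$, and this requires some geometry.

## 3 Complex geometry of the support

A dilation of $\mathbb C^n$ preserves our hypotheses and (1.2), so until subsection 4.3 we set $\hbar=1$ and $c=m$.

Let $\theta^i=d\bar z_i|_{X^\circ}$, and let $\Pi^i=\bar\nabla\theta^i$, where $\bar\nabla$ is the $(0,1)$ covariant derivative. Thus $\Pi$ is the conjugate of the second fundamental form. In a unitary frame,
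$$\sum_i\theta^i_j\overline{\theta^i_k}=\delta_{jk},\qquad\nabla^{1,0}\theta^i=0,\qquad\sum_i\Pi^i\otimes\overline{\theta^i}=0,\qquad S=-|\Pi|^2, \tag{3.1}$$
the last identity being the Gauss equation. Moreover $\Delta y=m$ and $|\partial y|^2\le y$. Hence, for convex $g$,
$$\Delta g(y)\le mg'(y)+yg''(y). \tag{3.2}$$
Since $m\ge2$, this gives $\Delta\log y\ge y^{-1}$ and $\Delta y^{-1/4}\le-\frac3{16}y^{-5/4}$.

**Lemma 3.1.** *Near $D$, the forms $F(H)$ and $\mathrm{Ric}$ extend smoothly to $\bar X$. Furthermore,*
$$|\nabla^j\Pi|=O(r^{-1-j}),\qquad|\nabla^jF(H)|=O(r^{-2-j}),\qquad\Phi(H)=r^{-2}\Phi_\infty+O(r^{-3}),$$
*where $\Phi_\infty$ is the left side of (1.2) minus the right side, extended smoothly off $D$.*

*Proof.* The Gauss map sends a point to the intersection of its projective tangent space with the hyperplane at infinity. By transversality it extends holomorphically across $D$. So $TX$ extends as a smooth Hermitian subbundle $\mathcal T$ of the trivial bundle, and $\mathrm{Ric}$ is the curvature of $\det\mathcal T$. On $D$ there is a metric exact sequence $0\to\mathcal O(-1)\to\mathcal T\to TD(-1)\to0$, whence $\mathrm{Ric}|_D=\mathrm{Ric}_D-m\omega_{FS}$. Also $F(H)=F(\hat H)-\gamma\omega_{FS}$.

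Where $|z_1|$ is comparable to $r$, the $j$th derivatives of $z_l/z_1$ are $O(r^{-j})$, and those of $1/z_1$ are $O(r^{-1-j})$. This gives the derivative bounds. It also gives $\Lambda\Omega=r^{-2}\Lambda_D(\Omega|_D)+O(r^{-3})$ for any smooth $(1,1)$-form $\Omega$ near $D$, and the formula for $\Phi(H)$ follows. ∎

**Lemma 3.2.** *The space $\mathcal H$ is complete. The operator $(Z_1,\dots,Z_n)$ is closed and bounded below, and the $Z_i$ have no non-zero finite-dimensional invariant subspace. If $W$ is uniformly equivalent to $H$ and $H^{-1}W\to1$ at infinity, then $h_W-h_H$ is compact.*

*Proof.* Regard $f$ as a $d$-tuple of holomorphic functions on $X$. For large $R$, the maximum principle and the mean value inequality bound $\sup_{r\le R}|f|$ by the $L^2$ norm over $R-1<r<R+1$. Sections of a coherent subsheaf of $\mathcal O_X^{\,d}$ are closed under locally uniform convergence [16], so $\mathcal H$ is complete.

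The same estimate gives $h_H(f)\le C\sum h_H(z_if)$, and multiplication operators are closed. By Montel's theorem, restriction to a bounded set is compact, which gives the last assertion. Finally, a finite-dimensional invariant subspace would contain a joint eigenvector. This is a section supported at a point, so it vanishes. ∎

Say that a metric on $E$ has the *extension property* if every square-integrable holomorphic section on a punctured neighbourhood of any $p\in\Sigma$ extends to a section of $\mathcal E$. Curvature inequalities below are meant in the sense of Nakano.

**Lemma 3.3.** *There is a metric $H^\sharp\ge H$ with the extension property, equal to $H$ outside a bounded set, such that $H^{-1}H^\sharp\to\infty$ at $\Sigma$ and $F(H^\sharp)+\mathrm{Ric}\ge-C\omega_{FS}$ on $X^\circ$.*

*Proof.* Since $X^\circ$ is quasi-affine, $E$ and $(K_X\otimes\det E)^{-1}$ are generated by finitely many regular sections. The resulting quotient metrics are Griffiths semipositive. By the Demailly–Skoda theorem [17, Ch. VII], $E\otimes\det E$ is then Nakano semipositive, and hence so is $E\otimes K_X^{-1}$. This gives a semialgebraic metric $H_1$ on $E$ with $F(H_1)+\mathrm{Ric}\ge0$.

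Near $p\in\Sigma$, put $\rho=|z-p|$. Multiplying $H_1$ by a negative power of $\rho$ preserves the curvature inequality. By Łojasiewicz's inequality we may therefore assume $H_1\ge\rho^{-2l}H$ near $p$, with $l$ as large as we like.

Let $\pi:\tilde X\to X$ be a resolution, isomorphic over $X^\circ$, on which the maximal ideal $\mathfrak m$ of $p$ generates an invertible ideal $\mathcal J$. Below, $l_1,l_2,l_3$ are independent of $l$. Near $\pi^{-1}(p)$ the Jacobian of $\pi$ is bounded below by a power of $\rho$. So a holomorphic section $g$ that is square-integrable for $H_1$ has components in $\pi_*\mathcal J^{\,l-l_1}$. The module $\bigoplus_l\pi_*\mathcal J^l$ is finite over $\bigoplus_l\mathfrak m^l$ [18, 3.3.2], and so $g\in\mathfrak m^{l-l_2}(\pi_*\mathcal O_{\tilde X})_p^{\,d}$.

Let $N\subset(\pi_*\mathcal O_{\tilde X})_p^{\,d}$ consist of the germs lying in $\mathcal E$ away from $p$. By the Artin–Rees lemma, $g\in\mathfrak m^{l-l_3}N$. Since $N/\mathcal E_p$ has finite length, $g\in\mathcal E_p$ when $l$ is large. Now glue $H_1$ to $H$ by a partition of unity and use Lemma 3.1. ∎

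The manifold $X^\circ$ is closed in $\mathbb C^n\setminus\Sigma$, so it carries a complete Kähler metric. The Hörmander–Demailly theorem [17, VIII.6.1], applied to $E\otimes K_X^{-1}$, therefore gives the following statement.

*Let $W^\sharp$ have the extension property, let $\varphi\in C^\infty(\mathbb C^n)$, and suppose $\Theta=i\partial\bar\partial\varphi+F(W^\sharp)+\mathrm{Ric}>0$. Let $v$ be a smooth section of $E$ which near $\Sigma$ is a holomorphic section of $\mathcal E$, with $\bar\partial v$ square-integrable. Then there is $u$ such that $v-u$ is a holomorphic section of $\mathcal E$ on $X$ and*
$$\int|u|^2_{W^\sharp}e^{-\varphi}\le\int\langle\Theta^{-1}\bar\partial v,\bar\partial v\rangle_{W^\sharp}e^{-\varphi}, \tag{3.3}$$
*provided the right side is finite.*

Our first use of it is a version of weighted polynomial approximation, cf. [19].

**Lemma 3.4.** *$M$ is dense in $\mathcal H$, and dense in $\mathcal D$ for the graph norm.*

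*Proof.* Let $j\in\{0,1\}$, and let $f\in\mathcal H$ satisfy $h_{y^jH}(f)<\infty$. Take $\kappa\ge C$ in Lemma 3.3, put $N_0=2\kappa+2$, and set
$$W^\sharp=H^\sharp y^{-\kappa}(N_0+r^2)^{\kappa+j},\qquad\varphi_N=N\log(1+r^2/N).$$
On $\mathbb C^n$ the eigenvalues of $i\partial\bar\partial\varphi_N$ are $(1+r^2/N)^{-1}$ and $(1+r^2/N)^{-2}$, which increase with $N$. So for $N\ge N_0$ we have $\Theta\ge\frac12i\partial\bar\partial\varphi_N$, and this is at least $\omega/8$ on $r^2\le N$.

Let $\chi_N$ be a cut-off with bounded gradient, equal to $1$ for $r^2\le\frac12\sqrt N$ and to $0$ for $r^2\ge\sqrt N$. We have $\varphi_N\le r^2$ everywhere, and $\varphi_N\ge r^2-\frac12$ on $\operatorname{supp}\chi_N$. Thus (3.3) with $v=\chi_Nf$ gives holomorphic sections $\chi_Nf-u_N$ converging to $f$ for $h_{y^jH}$. Each is square-integrable against a negative power of $y$, so it has a pole of finite order along $D$. By GAGA it belongs to $M$. ∎

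## 4 Solutions from Bergman inner products

Following the ansatz of [2], we look for the starting bounds among the inner products $h_W$. The first subsection estimates $Q_{h_W}$ from both sides, and the other two prove the main theorems.

### 4.1 A two-sided estimate

Choose cut-offs $\zeta_p$, equal to $1$ near $p\in\Sigma$, with disjoint supports in balls of radius $\frac12$ about these points. Write
$$\bar z_i=w_i+e_i,\qquad e_i=\sum_p\zeta_p(\bar z_i-\bar p_i).$$
Then $\sum|e_i|^2\le\frac14$, and $w_i$ is locally constant near $\Sigma$.

We consider smooth metrics $W\le W^\sharp$ on $E$ such that:

- $W$ is uniformly equivalent to $H$, and $W^\sharp$ has the extension property;
- $W^\sharp\ge2W$ on the supports of the $\zeta_p$;
- $W^\sharp=W$ outside a compact set $K\subset X$ containing these supports.

Put
$$\mathcal R=F(W^\sharp)+\mathrm{Ric},\qquad\kappa_0=\sup_{K\setminus\Sigma}\,|W^{-1}W^\sharp|\sum|\bar\partial w_i|^2<\infty,$$
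and regard $\mathcal R$ as an operator on $E$-valued $(0,1)$-forms. Norms, integrals and adjoints refer to $We^{-r^2}$, and $P$ is the orthogonal projection onto $\mathcal H$. For $f\in\mathcal D$ we have $Z_i^\dagger f=P(\bar z_if)$. Hence $\mathcal D\subset\mathcal D_{h_W}$, and
$$Q_{h_W}(f)+m\|f\|^2=\sum\operatorname{dist}(\bar z_if,\mathcal H)^2. \tag{4.1}$$

**Lemma 4.1.** *If $\mathcal R\ge-\frac12$, then $\mathcal D_{h_W}=\mathcal D$.*

*Proof.* Let $g$ be a bounded smooth function on $\mathbb C^n$. Subtracting $\sum\zeta_p(g-g(p))$ and applying (3.3) gives $\|(1-P)gP\|\le C\sup|dg|$. The same holds for $\bar g$, so $\|[P,g]\|\le2C\sup|dg|$.

Put $s=(1+\epsilon r^2)^{-1/2}$. Taking $g=y^{1/2}s$ and $g=z_is$ and letting $\epsilon\to0$, we see that $P$ preserves the domain of multiplication by $r$, and that $[z_i,P]$ is bounded on it. For $f\in\mathcal D_{h_W}$ we may therefore pair $Z_i^\dagger f$ with $P(\bar z_is^2f)\in\mathcal D$. This gives
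$$\|z_isf\|^2\le\big(\|Z_i^\dagger f\|+C\|f\|\big)\,\|z_is^2f\|.$$
Since $s\le1$, the norm $\|z_isf\|$ stays bounded as $\epsilon\to0$, and so $f\in\mathcal D$. ∎

Let $\chi:X^\circ\to[0,1]$ be smooth and equal to $1$ outside a bounded set. Let $U\subset X\setminus K$ be an open set containing the unit neighbourhood of $\operatorname{supp}\chi$. Suppose that, for a $1$-Lipschitz function $\ell\ge1$ and all $j\ge0$,
$$|\nabla^j\Pi|\le C_j\ell^{-1-j},\qquad|\nabla^jF(W)|\le C_j\ell^{-2-j},\qquad|\nabla^j\chi|\le C_j\ell^{-j}\qquad\text{on }U. \tag{4.2}$$

**Proposition 4.2.** *Assume one of the following conditions:*

$(-)$ *$\Lambda F(W)\le0$ off $U$;*

$(+)$ *$\mathcal R\ge-\frac12$ on $U$, $\mathcal R\ge0$ off $U$, and $\mathcal R\ge\kappa_0$ on $K$.*

*Then, with the corresponding sign, every $f\in\mathcal D$ satisfies*
$$\pm Q_{h_W}(f)\le\int_U\Big\langle\Big(\mp\Phi(W)+\tfrac12(1-\chi)^2|\Pi|^2+C\ell^{-3}\Big)f,f\Big\rangle, \tag{4.3}$$
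*where $C$ depends only on $n$, the rank, and finitely many of the $C_j$.*

*Proof.* We suppress the index $i$, which is summed in all scalar products. Let $\nabla$ be the Chern connection of $We^{-r^2}$, coupled to the Levi-Civita connection. Put $L=\bar\nabla^*\bar\nabla$ and $\Box=\bar\partial\bar\partial^*+\bar\partial^*\bar\partial$. On $U$ we have $[\nabla_j,\nabla_{\bar k}]=\delta_{jk}+O(\ell^{-2})$, and the Bochner–Kodaira formula reads $\Box=L+1+\mathcal R$ on $(0,1)$-forms.

Write $O_k$ for a finite linear combination of covariant derivatives of $f$ whose coefficients, with all their derivatives, are $O(\ell^{-k})$. Elliptic estimates for $\bar\partial f=0$ on balls of a fixed small radius give
$$\int_{\operatorname{supp}\chi}|O_k|\,|O_l|\le C\int_U\ell^{-k-l}|f|^2 .$$
This also justifies the integrations by parts at infinity. We use $\approx$ for equality up to $C\int_U\ell^{-3}|f|^2$, and put $I(g)=\int g|\Pi|^2|f|^2$.

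Let $\alpha=\bar\partial(\bar zf)=f\theta$. Then $\bar\nabla\alpha=f\Pi=O_1$ and $\bar\nabla\bar\nabla\alpha=O_2$. Commuting derivatives gives
$$\bar\nabla L\alpha=\bar\nabla\alpha+O_2. \tag{4.4}$$
The form $\eta=(\Box-1)\alpha=L\alpha+O_2$ is $\bar\partial$-closed and is $O_1$. By (4.4), $L\eta=\eta+O_2$, so $\bar\partial\bar\partial^*\eta=2\eta+O_2$. Therefore
$$\beta=\tfrac12\chi\eta\qquad\text{satisfies}\qquad\bar\partial\bar\partial^*\beta=\chi\eta+O_2 .$$
For $g=\chi$ or $\chi^2$, the third identity in (3.1) and (4.4) give
$$\langle\alpha,g\eta\rangle\approx\langle\bar\nabla(g\alpha),\bar\nabla\alpha\rangle=I(g),\qquad\langle\eta,g\eta\rangle\approx\langle\bar\nabla\alpha,g\bar\nabla L\alpha\rangle\approx I(g).$$
Since $\langle\alpha,\bar\partial\bar\partial^*\beta\rangle=\langle\alpha+\eta,\beta\rangle$, it follows that
$$2\langle\alpha,\beta\rangle\approx\langle\alpha,\bar\partial\bar\partial^*\beta\rangle\approx I(\chi),\qquad2\|\bar\partial^*\beta\|^2\approx\|\bar\partial\bar\partial^*\beta\|^2\approx I(\chi^2). \tag{4.5}$$
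If a smooth form $\xi$ vanishes near $\Sigma$ and is $O_0$ at infinity, then $\bar\partial^*\xi\perp\mathcal H$. Thus
$$\operatorname{dist}(\bar zf,\mathcal H)^2=2\operatorname{Re}\langle\alpha,\xi\rangle-\|\bar\partial^*\xi\|^2+\operatorname{dist}(\bar zf-\bar\partial^*\xi,\mathcal H)^2. \tag{4.6}$$

*The lower bound.* Discard the last term of (4.6), and take $\xi=\zeta\alpha-\beta$. Here $\zeta$ vanishes near $\Sigma$, equals $1$ outside its $\epsilon$-neighbourhood, and has gradient $O(1/\epsilon)$. By (3.1),
$$\|\bar\partial^*(\zeta\alpha)\|^2=\|\nabla^{1,0}(\zeta f)\|^2=\|f\bar\partial\zeta\|^2+\big\langle(m+\Lambda F(W))\zeta f,\zeta f\big\rangle .$$
As $|f|$ is bounded near $\Sigma$, we have $\|f\bar\partial\zeta\|^2=O(\epsilon^{2m-2})\to0$. Using $(-)$ and (4.5), we obtain
$$Q_{h_W}(f)\ge-\int_U\langle\Lambda F(W)f,f\rangle+I(\chi-\tfrac12\chi^2)-C\int_U\ell^{-3}|f|^2 .$$
This is (4.3), because $\Phi(W)=\Lambda F(W)-\frac12|\Pi|^2$.

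*The upper bound.* Take $\xi=\beta$, and apply (3.3) to $v=wf-\bar\partial^*\beta$ with $\varphi=r^2$. Since $2W\le W^\sharp$ on the support of $e$, the last term of (4.6) is at most
$$\|ef+u\|^2\le2\|ef\|^2+\int\big\langle(1+\mathcal R)^{-1}\bar\partial v,\bar\partial v\big\rangle_{W^\sharp}.$$
On $K$ the total integrand is at most $(\frac12+1)|f|^2\le m|f|^2$. Off $K\cup U$ it is at most $|\alpha|^2=m|f|^2$. On $U$ we have $\bar\partial v=\alpha-\bar\partial\bar\partial^*\beta$ and $(1+\mathcal R)^{-1}=1-\mathcal R+O(\ell^{-4})$. By (3.1) and (4.5), the integral over $U$ is therefore
$$\approx\int_U\big\langle(m-\Lambda F(W)+|\Pi|^2)f,f\big\rangle-2I(\chi)+I(\chi^2).$$
The first two terms of (4.6) contribute $\approx I(\chi-\frac12\chi^2)$. Adding these gives (4.3). ∎

Fix a constant $\kappa$ so large that:

- $\pm\Phi(y^{\mp\kappa}H)\ge|\Pi|^2+2r^{-2}$ for large $r$;
- $\Lambda F(y^\kappa H)\le-y^{-1}$ on $X^\circ$;
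- $F(y^{-\kappa}H^\sharp)+\mathrm{Ric}$ is at least $\omega_{FS}$ on $X^\circ$, and at least $(\kappa_0+1)\omega$ on $K$.

Here $K$, $\kappa_0$ and the $\zeta_p$ are chosen for the pair $(H,H^\sharp)$. Such a $\kappa$ exists by Lemmas 3.1 and 3.3, since $\Delta\log y\ge y^{-1}$ and the subbundle metric $H$ has $\Lambda F(H)\le0$ near $\Sigma$.

**Corollary 4.3.** *Fix a sign, and let $W_R$ be a family of metrics, each uniformly equivalent to $H$. Suppose that:*

1. *on each bounded set and for large $R$, $W_R$ is a constant multiple of $He^{g_R}$, where $g_R\to\mp\kappa\log y$ in $C^\infty_{\rm loc}(\mathbb C^n)$;*
2. *$|\nabla^jF(W_R)|\le C_jr^{-2-j}$ outside a fixed bounded set, uniformly in $R$.*

*Then there is a constant $C$ such that, for all large $r_1$ and all $R\ge R(r_1)$,*
$$\pm Q_{h_{W_R}}(f)\le\int_{r\ge r_1}\big\langle(\mp\Phi(W_R)+Cr^{-3})f,f\big\rangle\qquad(f\in\mathcal D). \tag{4.7}$$
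*For the upper sign we also have $\mathcal R\ge-\frac12$, so that $\mathcal D_{h_{W_R}}=\mathcal D$.*

*Proof.* Define $W_R^\sharp$ by replacing $H$ with $H^\sharp$ on $K$. Take $\ell=r$ and $U=\{r>r_1/4\}$. Let $\chi$ be a fixed function of $r/r_1$, equal to $0$ for $r\le r_1/2$ and to $1$ for $r\ge r_1$. The constants in (4.2) are independent of $r_1$ and $R$.

For large $r_1$, hypothesis 2 gives $\mathcal R\ge-\frac12$ on $U$. On $r\le r_1$, the difference $F(W_R)-F(y^{\mp\kappa}H)$ tends uniformly to zero. By the choice of $\kappa$, condition $(\pm)$ therefore holds for large $R$, and the integrand in (4.3) is non-positive on $r_1/4<r<r_1$. ∎

### 4.2 Existence and uniqueness: finale

*Proof of Theorem 1.1.* Density is Lemma 3.4, and uniqueness follows from Corollary 2.3 and Lemma 3.2.

**Existence.** Assume (1.2), so that $\Phi(H)=O(r^{-3})$. For $R\ge1$, set
$$\sigma(x)=4\log(1+x^{-1/4}),\qquad x=y/R^2,\qquad W_R^\pm=He^{\pm\kappa\sigma(x)}.$$
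Put $\vartheta=(1+x^{1/4})^{-1}$. The first two derivatives of $\sigma(y/R^2)$ with respect to $y$ are $-\vartheta/y$ and $\vartheta\big(1+\frac14(1-\vartheta)\big)/y^2$. By (3.2),
$$\Delta\sigma(y/R^2)\le-\tfrac34\,\vartheta/y\le-\tfrac38\,y^{-5/4}. \tag{4.8}$$
The $j$th derivative is $O(y^{-j})$ uniformly in $R$, and $\sigma(x)=-\log x+4\log(1+x^{1/4})$. So Corollary 4.3 applies to both families. By (4.8),
$$\pm\Phi(W_R^\pm)\ge\tfrac38\kappa\,y^{-5/4}-O(r^{-3}),$$
uniformly in $R$. Choosing first $r_1$ and then $R$ large makes the right side of (4.7) non-positive.

Thus $h_\pm=h_{W_R^\pm}$ are a supersolution and a subsolution, with $h_-\le h_+$. Proposition 2.1 gives a solution $h$ between them. Both $h_\pm-h_H$ are compact, so $h-h_H$ is compact. By uniqueness, the upper and lower sequences of bounds have the same limit.

**Necessity of (1.2).** Suppose that $h$ is a solution with $h-h_H$ compact, but that $\Phi_\infty\ne0$. Choose the sign so that the largest eigenvalue $\mu$ of $\pm\Phi_\infty$ over $D$ is positive, and let it be attained at $p_\infty\in D$. Extend $\tau=\mu\mp\Phi_\infty$ to a smooth, non-negative, $\hat H$-Hermitian endomorphism near $D$. We shall touch $h$ with a test inner product and contradict Lemma 2.2.

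*Step 1: the test metrics.* Choose a smooth function $\varrho\ge0$ on $(0,\infty)$ which vanishes exactly on $[1,2]$, equals $-\kappa\log x$ for $x\le\frac14$, and equals $1$ for $x\ge4$. Choose a cut-off $\zeta$ supported in $(\frac14,4)$ and equal to $1$ on $[\frac12,3]$. With $x=y/R^2$ and a small fixed $\epsilon>0$, put
$$\Xi_R=\varrho(x)+\epsilon\zeta(x)\tau,\qquad W_R=He^{\pm\Xi_R},\qquad k_R=h_{W_R}.$$
The families $He^{\Xi_R}$ and $He^{-\Xi_R}$ satisfy Corollary 4.3 with the upper and lower sign, respectively. We bound $\mp\Phi(W_R)+Cr^{-3}$ in three regions.

- If $x$ lies in a sufficiently small neighbourhood of $[1,2]$, then $\varrho'$ and $\varrho''$ are small. For small $\epsilon$ and large $R$, Lemma 3.1 gives the upper bound $y^{-1}(\tau-\mu/2)$. Here $\epsilon\tau\le\Xi_R\le C$.
- For all other $x\ge\frac14$, the expression is $O(R^{-2})$, and $\Xi_R$ has a positive lower bound.
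- For $x\le\frac14$ and $r\ge r_1$, it is non-positive by the choice of $\kappa$. Again $\Xi_R$ has a positive lower bound.

So there are $b,C'>0$, independent of $R$, such that the expression is at most $R^{-2}\big(-b+C'(1-e^{-\Xi_R})\big)$, and this bound is non-negative on $r<r_1$. By (4.7),
$$\pm Q_{k_R}\le q_R:=R^{-2}\big(-b\,k_R\pm C'(k_R-h_H)\big). \tag{4.9}$$

*Step 2: peak sections* (cf. [20]). Choose $p_R\in X$ tending to $p_\infty$, with $x(p_R)=\frac32$. Let $s$ be a local holomorphic section of $\mathcal E$ near $p_\infty$, with $0\ne s(p_\infty)\in\ker\tau$. Let $v_R$ be $s\exp(z\cdot\bar p_R-\frac12|p_R|^2)$, cut off between distances $\frac12\sqrt R$ and $\sqrt R$ from $p_R$.

Before cutting off, its weighted square norm is $|s|_H^2e^{-|z-p_R|^2}$. Hence $\|\bar\partial v_R\|/\|v_R\|\to0$. Moreover $|\Xi_Rs|/|s|\to0$ uniformly on its support. Correct $v_R$ by (3.3), using the metric $(He^{\Xi_R})^\sharp$, and normalize. We obtain $g_R\in\mathcal H$ tending weakly to zero, with
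$$h_H(g_R)=1,\qquad h_{He^{\Xi_R}}(g_R)\to1 .$$
By the Cauchy–Schwarz inequality, $h_{He^{-\Xi_R}}(g_R)\to1$ too. Since $h-h_H$ is compact, $k_R(g_R)/h(g_R)\to1$.

*Step 3: the contact vector.* Let $\lambda_R$ be the infimum of $k_R/h$ for the upper sign, and its supremum for the lower sign. Step 2 gives $\pm(\lambda_R-1)\le o(1)$. The form $k_R-e^{\pm1}h$ is compact, so for large $R$ the value $\lambda_R$ is attained at some $f_R$ with $h(f_R)=1$.

We claim that $f_R\to0$ weakly. For the upper sign, this holds because $k_R(f_R)$ is bounded while $\Xi_R\to\infty$ on bounded sets. For the lower sign, let $f$ be a weak limit along a subsequence. Then $k_R(f)\to0$ by dominated convergence, and so
$$1-o(1)\le k_R(f_R)\le h_H(f_R-f)+o(1)=1-h(f)+o(1).$$
Thus $f=0$. In both cases $h_H(f_R)\to1$, and since $\pm(k_R-h_H)\ge0$ we also get $k_R(f_R)\to1$. Hence $q_R(f_R)<0$ for large $R$. But Lemma 2.2, applied to the ordered pair formed by $k_R$ and $\lambda_Rh$, shows by (4.9) that $q_R(f_R)\ge0$. This contradiction proves (1.2).

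**Polystability.** On each component of $D$, a conformal change of $H_D$ converts (1.2) into the equation $\Lambda_DF=\text{const}$, and the constant determines $\gamma$. By the Kobayashi–Hitchin correspondence [21, 22], that equation is solvable exactly when the bundle is slope polystable. ∎

**Remark 4.4.** The twist in (1.2) can be checked on the cone $z_1^2+z_2^2+z_3^2=0$, with $\mathcal E=\mathcal O$. Here $S_D=1$, so (1.2) holds with the standard metric and $\gamma=-\frac12$. By uniqueness the solution is invariant under $U(1)\times SO(3)$, so $\sum Z_i^\dagger Z_i$ is a scalar $A_j$ in degree $j$. Taking the trace of (1.1) over degrees at most $j$ gives
$$A_j=\frac{2\hbar(j+1)^2}{2j+1}=\hbar\Big(j+\tfrac32+O(j^{-1})\Big).$$
The weight $r^{2\gamma}$ gives $\hbar(j+2+\gamma)$, which agrees precisely when $\gamma=-\frac12$.

### 4.3 The classical limit

*Proof of Theorem 1.2.* The construction of $H_{\rm cl}$ follows Bando [23] and Ni [24]. The metric $H$ is smooth on $M^{**}$. Donaldson's theorem [25] solves the Dirichlet problem for $\Lambda F=0$ on a compact Kähler manifold with boundary. After a conformal change, it gives metrics $H_t$ on $X\cap\{r\le t\}$ with $\Phi(H_t)=0$ and boundary value $H$.

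The standard inequality $\Delta\log\operatorname{tr}(H^{-1}H_t)\ge-|\Phi(H)|-|\Phi(H_t)|$ also holds with the two metrics exchanged. Since $\Phi(H)=O(y^{-3/2})$ and $\Delta y^{-1/4}\le-\frac3{16}y^{-5/4}$, the maximum principle gives
$$\operatorname{tr}\big((H^{-1}H_t)^{\pm1}\big)\le(\operatorname{rank}E)\exp(Cy^{-1/4}).$$
The Bando–Siu interior estimate [26, Theorem C.1] bounds all derivatives of $\log(H^{-1}H_t)$ in terms of its supremum, the mean curvature and the background geometry. We apply it on rescaled balls of radius comparable to $y^{1/2}$. A subsequence then converges to the required $H_{\rm cl}$, and $|\nabla^jF(H_{\rm cl})|=O(y^{-1-j/2})$. The same differential inequality gives uniqueness.

Now put $y_p=1+|z-p|^2/\hbar$, and consider
$$W^\pm=H_{\rm cl}\exp\Big(\pm C_*\hbar^{1/2}y^{-1/4}\pm\kappa\sum_{p\in\Sigma}\sigma(y_p/R^2)\Big).$$
Dilate by $\hbar^{-1/2}$, so that Planck's constant becomes $1$. From now on distances and curvatures refer to the dilated metric. Let $K$ be the union of the unit balls about $\Sigma$. Obtain $W^\sharp$ by multiplying $W^\pm$ by a fixed smooth function of the distance $\rho$ to $\Sigma$, which is at least $1$, equals $\rho^{-2l}$ for $\rho\le\frac12$, and equals $1$ for $\rho\ge1$. For large $l$ this has the extension property, since $M^{**}/M$ has finite length. The constant $\kappa_0$ is bounded independently of $\hbar$.

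Take $\chi$ and $U$ as in Corollary 4.3, with $\rho$ in place of $r$. If $\Sigma$ is empty, take $\chi=1$ and $U=X$. Let $\ell$ be the minimum of $\ell_0=(y/\hbar)^{1/2}$ and the $y_p^{1/2}$. As long as $C_*\hbar^{1/2}\le1$, the bounds (4.2) hold uniformly in $\hbar$, $r_1$, $R$ and $C_*$. By (3.2) and (4.8),
$$\pm\Phi(W^\pm)\ge\tfrac3{16}C_*\ell_0^{-3}+\tfrac38\kappa\sum_py_p^{-5/4}. \tag{4.10}$$

As $\hbar\to0$, the variety and $H_{\rm cl}$ converge smoothly to flat ones on balls of fixed radius about $\Sigma$. Choose $\kappa$ for this flat model as in subsection 4.1. Next choose $C_*$ and $r_1$ so that the right side of (4.10) exceeds $2C\ell^{-3}$ on $U$, with $C$ as in (4.3), and so that $\mathcal R\ge-\frac12$ on $U$ for small $\hbar$. Then choose $R$ so that the remaining inequalities in $(\pm)$ hold strictly in the flat model. They persist for small $\hbar$. The term $(1-\chi)^2|\Pi|^2$ is $O(\hbar)$ and supported in $\rho\le r_1$, so it too is absorbed by (4.10).

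By Proposition 4.2 and Lemma 4.1, $h_{W^-}\le h_{W^+}$ are a subsolution and a supersolution. Proposition 2.1 and uniqueness place $h_\hbar$ between them. The stated bounds follow from $\sigma(x)\le4x^{-1/4}$. ∎

## 5 Conclusions

For sheaves of dimension at least two that are smooth and transverse at infinity, Nekrasov's equation obeys a Kobayashi–Hitchin correspondence. Its solutions with the asymptotics considered here are in bijection with twisted HYM metrics at infinity, for every $\hbar>0$ and whatever the isolated singularities. The method of nested bounds, used in [9] for a scalar recurrence, needs neither symmetry nor integrability once the continued fraction is read as an operator mean.

Some cases of the proposal in [4] are not settled here. Our starting bounds use a decaying superharmonic function, which excludes curves. We have not treated supports or sheaves that are singular at infinity, or supports tangent to the hyperplane there. Finally, Theorem 1.2 does not cover singular $X$ or singular $M^{**}$, where one would need to control the classical metric near the singular points.

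## References

[1] A.D. King, Moduli of representations of finite-dimensional algebras, *Quart. J. Math.* **45** (1994) 515–530.

[2] L. Cornalba and W. Taylor IV, Holomorphic curves from matrices, *Nuclear Phys. B* **536** (1999) 513–552.

[3] J. Arnlind, J. Hoppe and M. Kontsevich, Quantum minimal surfaces, arXiv:1903.10792.

[4] G. Bhattacharya and M. Kontsevich, A generalization of King's equation via noncommutative geometry, arXiv:2003.03171.

[5] N. Nekrasov and A. Schwarz, Instantons on noncommutative $\mathbb R^4$, and (2,0) superconformal six dimensional theory, *Comm. Math. Phys.* **198** (1998) 689–703.

[6] K. Furuuchi, Instantons on noncommutative $\mathbb R^4$ and projection operators, *Prog. Theor. Phys.* **103** (2000) 1043–1068.

[7] N. Nekrasov, Noncommutative instantons revisited, *Comm. Math. Phys.* **241** (2003) 143–160.

[8] P. Kraus and M. Shigemori, Non-commutative instantons and the Seiberg–Witten map, arXiv:hep-th/0110035.

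[9] P.A. Clarkson, A. Dzhamay, A.N.W. Hone and B. Mitchell, Special solutions of a discrete Painlevé equation for quantum minimal surfaces, arXiv:2503.14436.

[10] J. Hoppe, Quantum states from minimal surfaces, arXiv:2502.18422.

[11] G. Felder and J. Hoppe, Orthogonal polynomials with complex densities and quantum minimal surfaces, *SIGMA* **21** (2025) 103.

[12] X. Wang, Canonical metrics on stable vector bundles, *Comm. Anal. Geom.* **13** (2005) 253–285.

[13] T. Abe and M. Yoshinaga, Splitting criterion for reflexive sheaves, *Proc. Amer. Math. Soc.* **136** (2008) 1887–1891.

[14] F. Kubo and T. Ando, Means of positive linear operators, *Math. Ann.* **246** (1980) 205–224.

[15] W.A. Coppel, Matrix quadratic equations, *Bull. Austral. Math. Soc.* **10** (1974) 377–401.

[16] H. Grauert and R. Remmert, *Theory of Stein Spaces*, Springer (1979).

[17] J.-P. Demailly, *Complex Analytic and Differential Geometry*, Institut Fourier (2012).

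[18] A. Grothendieck, Éléments de géométrie algébrique III, première partie, *Publ. Math. IHÉS* **11** (1961).

[19] B.A. Taylor, On weighted polynomial approximation of entire functions, *Pacific J. Math.* **36** (1971) 523–539.

[20] G. Tian, On a set of polarized Kähler metrics on algebraic manifolds, *J. Differential Geom.* **32** (1990) 99–130.

[21] K. Uhlenbeck and S.-T. Yau, On the existence of Hermitian-Yang-Mills connections in stable vector bundles, *Comm. Pure Appl. Math.* **39** (1986) S257–S293.

[22] M. Lübke and A. Teleman, *The Kobayashi–Hitchin Correspondence*, World Scientific (1995).

[23] S. Bando, Einstein–Hermitian metrics on non-compact Kähler manifolds, in *Einstein Metrics and Yang–Mills Connections*, Dekker (1993) 27–33.

[24] L. Ni, The Poisson equation and Hermitian–Einstein metrics on holomorphic vector bundles over complete noncompact Kähler manifolds, *Indiana Univ. Math. J.* **51** (2002) 679–704.

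[25] S.K. Donaldson, Boundary value problems for Yang–Mills fields, *J. Geom. Phys.* **8** (1992) 89–122.

[26] A. Jacob and T. Walpuski, Hermitian Yang–Mills metrics on reflexive sheaves over asymptotically cylindrical Kähler manifolds, arXiv:1603.07702.
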